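\documentclass{amsart}

\usepackage{amssymb}
\usepackage{cite}

\numberwithin{equation}{section}

\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\I}{\mathcal{I}}
\newcommand{\Nm}{\mathcal{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\la}{\lambda}

\begin{document}

\title[Indices of class S]
{Reflection formulae for superconformal indices of class S}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{elliptic Macdonald polynomials, elliptic hypergeometric
integrals, superconformal index, exceptional Weyl groups}

\subjclass[2020]{33D52, 33D67, 33E05, 81T60}

\begin{abstract}
Two reflection formulae are proved for the sums of elliptic Macdonald
polynomials that give the superconformal indices of class S.
They imply the conjectured $E_6$, $E_7$ and $E_8$ symmetries of the
three-parameter indices of the Minahan--Nemeschansky theories of every rank.
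The sums are also shown to have integer coefficients and to be symmetric
in $p$ and $q$, and the rigid ones are evaluated as products.
\end{abstract}

\maketitle

\section{Introduction}
Superconformal indices have been a rich source of conjectures about
elliptic special functions
\cite{GPRR10,GRRY10,GRRY13,GRR13,GR12,RR25}. They are built from
\begin{equation*}
\theta(z)=\prod_{i\geq 0}(1-p^iz)(1-p^{i+1}/z),\qquad
\Gamma(z)=\prod_{i,j\geq 0}\frac{1-p^{i+1}q^{j+1}/z}{1-p^iq^jz},
\end{equation*}
and depend on a third parameter $t=\tau^2$.
Write $\Gamma(az^{\pm})=\Gamma(az)\Gamma(a/z)$.
For $y=(y_1,\dots,y_n)$ let $\det y=y_1\cdots y_n$ and
\begin{equation*}
\Delta_n(y)=\frac{(p;p)_{\infty}^{n-1}(q;q)_{\infty}^{n-1}}
{n!\prod_{i\neq j}\Gamma(y_i/y_j)},\qquad
K(y)=\frac{1}{\Gamma(t)}\prod_{i,j=1}^n\Gamma(ty_i/y_j).
\end{equation*}
The symbol $\int_c$ denotes the average over the torus
$\det y=c$, $\abs{y_1}=\dots=\abs{y_n}$.

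The Ruijsenaars operators in $x=(x_1,\dots,x_N)$ are
\begin{equation*}
D_r=\sum_{\substack{I\subseteq\{1,\dots,N\}\\ \abs{I}=r}}A_I(x)T_I,\qquad
A_I(x)=\prod_{i\in I,\,j\notin I}\frac{\theta(tx_i/x_j)}{\theta(x_i/x_j)},
\qquad 1\leq r\leq N,
\end{equation*}
where $T_I$ multiplies $x_i$ by $q$ for $i\in I$. They commute \cite{R87}.
Their joint eigenfunctions $P_{\la}(x)$, indexed by weakly decreasing
$\la\in\Z^N$, are the elliptic Macdonald polynomials \cite{LNS22}.
These are power series in $p$ that start with the Macdonald polynomial
$P_{\la}(x;q,t)$. Put
\begin{equation*}
\Nm_{\la}=\int_1\Delta_N(y)K(y)P_{\la}(y)P_{\la}(1/y).
\end{equation*}
Let $t^{\rho_h}=(\tau^{h-1},\tau^{h-3},\dots,\tau^{1-h})$, and for
nonnegative integers $\nu_1,\dots,\nu_l$ with sum $N$ let
\begin{equation*}
\psi_{\la}^{\nu}(\xi)=
\frac{P_{\la}(\xi_1t^{\rho_{\nu_1}},\dots,\xi_lt^{\rho_{\nu_l}})}{\Gamma(t)}
\prod_{i,j=1}^l\prod_{k=1}^{\min(\nu_i,\nu_j)}
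\Gamma(\tau^{\abs{\nu_i-\nu_j}+2k}\xi_i/\xi_j).
\end{equation*}

By an \emph{array} I mean a family $m=(m_{a,i})$ of nonnegative integers
whose $s\geq 3$ rows $m_a$ all have the same sum $\abs{m}$.
An array $\mu$ with $\abs{\mu}=N$ labels the theory of class S of
type $A_{N-1}$ on a sphere with $s$ regular punctures \cite{G12}.
In general no integral is known for its index.
Extending \cite{GRRY13}, Gaiotto, Rastelli and Razamat \cite{GRR13}
proposed the formula
\begin{equation}\label{index}
\I_{\mu}=\sum_{\la_1\geq\dots\geq\la_N=0}
\frac{\psi_{\la}^{\mu_1}(\xi_1)\cdots\psi_{\la}^{\mu_s}(\xi_s)}
{\Nm_{\la}\,\psi_{\la}^{(N)}(1)^{s-2}},
\qquad \xi^{\mu}:=\prod_{a,i}\xi_{a,i}^{\mu_{a,i}}=1,
\end{equation}
which I take as the definition. For arrays of the same shape set
\begin{equation*}
(m,m')=\sum_{a,i}m_{a,i}m'_{a,i}-(s-2)\abs{m}\abs{m'},
\end{equation*}
and call $\mu$ \emph{convergent} if
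\begin{equation}\label{conv}
(m,\mu-m)<0\quad\text{for all arrays $m\leq\mu$ with $0<\abs{m}<N$}.
\end{equation}
Then \eqref{index} converges as a formal power series in $\tau$ and $p/t^N$.
All results below concern these formal series.

Clearly $\I_{\mu}$ is symmetric in $\xi_{a,i}$ and $\xi_{a,j}$ when
$\mu_{a,i}=\mu_{a,j}$. Physics predicts much more.
For instance, let $n\geq 1$, let $(l_1,\dots,l_s)$ be one of
\begin{equation}\label{list}
\begin{array}{c|cccc}
\mathfrak{g} & D_4 & E_6 & E_7 & E_8 \\ \hline
(l_1,\dots,l_s) & (2,2,2,2) & (3,3,3) & (2,4,4) & (2,3,6)
\end{array}
\end{equation}
and let $N=nl_s$. Let row $a$ of $\mu$ consist of $l_a$ parts $N/l_a$,
except that for $n>1$ the last part of the last row is split into
$n-1$ and $1$. In the exceptional cases this array describes the rank $n$
Minahan--Nemeschansky theory \cite{MN97}, together with a free
hypermultiplet if $n>1$ \cite{BBT09,GR12}.
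Its index should therefore be invariant under the Weyl group $W(\mathfrak{g})$.

For $E_6$ and $n=1$ this conjecture goes back to Gadde, Rastelli, Razamat
and Yan \cite{GRRY10}. They computed the index from Argyres--Seiberg duality
\cite{AS07} with the inversion formula of \cite{SW06}, and found
$E_6$ characters in the first orders of its expansion.
Further checks to finite order are in \cite{AMS18,GRRY13,GR12}.
Proofs exist in degenerate limits, through Coulomb branches for $p=q=0$
\cite{BFN19} and through vertex algebras for $E_6$, $n=1$ and $t=q$ \cite{A18}.
With all three parameters present, van de Bult \cite{vdB11} settled $D_4$
with $n=1$, and Rains and Rosengren \cite{RR25} proved the S-duality
that exchanges two punctures of type $(N-1,1)$.
I know of no earlier proof of any exceptional case for general $p,q,t$.

To state the results, note that by homogeneity $\I_{\mu}$ depends only on
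\begin{equation*}
\delta=\xi_{1,1}\cdots\xi_{s,1}\qquad\text{and}\qquad
\zeta_{a,i}=\xi_{a,i}/\xi_{a,1}\quad(i\geq 2).
\end{equation*}
Let $\mu$ be convergent with $N\geq 2$, and let $\mu_{a,1}$ be a largest part
of row $a$. Let $e$ be the array with rows $(1,0,\dots,0)$, and put
\begin{equation*}
\varepsilon=(e,\mu)=\mu_{1,1}+\dots+\mu_{s,1}-(s-2)N.
\end{equation*}
Since $(e,e)=2$, condition \eqref{conv} forces $\varepsilon\leq 1$.
The main results are the following two reflection formulae.
\emph{If $\varepsilon=0$ then}
\begin{equation}\label{R0}
\I_{\mu}(\delta;\zeta)=\I_{\mu}(1/\delta;\delta\zeta).
\end{equation}
\emph{If $\varepsilon=1$ then $\mu-e$ is convergent and}
\begin{equation}\label{R1}
\I_{\mu}(\delta;\zeta)=\I_{\mu-e}(1/\delta;\delta\zeta)\,
\Gamma(\tau\delta^{\pm})
\prod_{\substack{a,\ i\geq 2\\ \mu_{a,i}=\mu_{a,1}}}
\Gamma\bigl(\tau(\delta\zeta_{a,i})^{\pm}\bigr).
\end{equation}
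The second formula relates polynomials in $N$ and in $N-1$ variables.
On the parameters both act like Katz's middle convolution \cite{K96}, that is,
as the reflection at the central node of a star-shaped Dynkin diagram
\cite{CB03,BTX10}.

The first formula settles the conjecture.
\emph{For every $n\geq 1$ and every case of \eqref{list}, $\mu$ is convergent and}
\begin{equation}\label{Weyl}
w\,\I_{\mu}=\I_{\mu}\qquad\textit{for all $w\in W(\mathfrak{g})$}.
\end{equation}
Here the exponentials of the simple roots are $\delta$ and the ratios
$\xi_{a,i+1}/\xi_{a,i}$, with $i<l_a$ for $a<s$ and $i<l_s-1$ for $a=s$.

An index must also have integer coefficients and treat $p$ and $q$ alike.
Neither is visible in \eqref{index}, whose terms are only rational in $q$.
Nevertheless, \emph{for every convergent $\mu$,}
\begin{equation}\label{int}
\I_{\mu}\in\Z[\xi^{\pm}]((\tau))[[p,q]]
\qquad\textit{and}\qquad \I_{\mu}(p,q)=\I_{\mu}(q,p).
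\end{equation}
In particular, for $n=1$ every coefficient of the series in \eqref{Weyl} is a
virtual character of $\mathfrak{g}$.

Iterating \eqref{R1} gives a summation formula.
\emph{If $\mu$ is convergent and rigid, meaning that $(\mu,\mu)=2$, then}
\begin{equation}\label{sum}
\I_{\mu}=\prod_{\substack{m\leq\mu\\ (m,\mu-m)=-1}}\Gamma(\tau\xi^m).
\end{equation}
For the rows $(1^N),(1^N),(N-1,1)$ the product is the index of a
bifundamental hypermultiplet, as required in \cite{GRR13}.
For $(4,2),(2^3),(1^6)$ it has $56$ factors. Such free theories were
tabulated in \cite{CD10}.
When $p=0$, so that $\Gamma(z)=1/(z;q)_{\infty}$, the equations
\eqref{R0}, \eqref{R1}, \eqref{Weyl} and \eqref{sum} become identities for
ordinary Macdonald polynomials.

The proofs rest on a device of Warnaar \cite{W05}. He obtained new elliptic
summations by specializing a transformation at a point where both sides are
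singular, so that only one term of a sum survives.
I apply this repeatedly to the eigenvalue equation of the $Q$-operator of
\cite{RR25}. Each singular point removes one integration, and the outcome
is the following product formula.
For $x=(x_1,\dots,x_k)$ with $0\leq k\leq N$, and $h=N-k$, let
\begin{equation*}
\psi_{\la,k}(x)=K(x)P_{\la}(t^{\rho_h},x)
\prod_{j=1}^h\Gamma(t^j)\prod_{i=1}^k\Gamma(\tau^{h+1}x_i^{\pm}).
\end{equation*}
This equals $\psi_{\la}^{(h,1^k)}(1,x)$ when $k<N$. Let
$\Phi(x,y)=\prod_{i,j}\Gamma(\tau(x_i/y_j)^{\pm})$.
\emph{Then, for $0\leq k<N$,}
\begin{equation}\label{prod}
\frac{\psi_{\la,1}(w)\psi_{\la,k}(x)}{\psi_{\la,0}}
=\int_{w\det x}\frac{\Delta_{k+1}(y)}{K(y)}\,\Phi(x,y)\,\psi_{\la,k+1}(y).
\end{equation}

Several ingredients have precedents. Residues of this kind are used in
\cite{Rains10}, and at a physical level of rigour in \cite{GRR13}.
Formula \eqref{prod} resembles the separation chain for Jack polynomials
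in \cite{KMS03}. The idea that a hidden symmetry becomes manifest in another
duality frame comes from physics \cite{AS07,CD10,G12}.

\section{Proofs of \eqref{R0}--\eqref{prod}}
I first construct $P_{\la}$, with the bounds needed for convergence, and prove
\eqref{prod}. This formula connects the sums for arrays with hook rows to one
another, and the other results are then reduced to three explicit products.

Fix a transcendental $q\in(0,1)$, and put $u=p/t$ and $v=p/t^N$.
A \emph{series} is a power of $\tau$ times a power series in $\tau$ and $v$
whose coefficients are Laurent polynomials over $\Q(q)$.
Integrals are taken coefficientwise. On functions holomorphic in
$(\mathbb{C}^*)^n$, the operation $\int_c$ keeps the powers of $\det y$ in
the Laurent expansion and replaces $\det y$ by $c$. Thus the variables may be
rescaled freely if $c$ is adjusted.

Let $W_{\la}=P_{\la}(\,\cdot\,;q,0)$ be the Macdonald polynomials at $t=0$,
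in $n$ variables. They form a $\Z[q]$-basis of the symmetric Laurent polynomials,
unitriangular for the dominance order, and $W_{\la+(1^n)}=\det\cdot\, W_{\la}$.
Let $\Delta_n^0$ be $\Delta_n$ at $p=0$, and let
$b_{\la}=\prod_{i<n}(q;q)_{\la_i-\la_{i+1}}$.
By \cite[Sections VI.4 and VI.9]{M95},
\begin{gather}
\int_c\Delta_n^0(y)W_{\la}(y)W_{\nu}(1/y)=\begin{cases}b_{\la}&\la=\nu\\
0&\la\neq\nu\end{cases}\qquad(\la_n=\nu_n=0),\label{orth}\\
\prod_{i=1}^{n-1}\prod_{j=1}^n\frac{1}{(x_i/y_j;q)_{\infty}}
=\sum_{\la_n=0}\frac{W_{\la}(x)W_{\la}(1/y)}{b_{\la}}.\label{Cauchy}
\end{gather}
As $\Delta_n/\Delta_n^0$ is a series, \eqref{orth} shows that integrating
a symmetric series against $\Delta_n$ gives a series.

The quotient $\theta(tz)/\theta(z)$ is $(1-tz)/(1-z)$ times a power series
in $t$ and $u$, in which the coefficient of $u^b$ involves only
$z^{-b},\dots,z^b$. Hence the coefficient of $t^au^b$ in $D_r$ maps $W_{\la}$
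to a symmetric Laurent polynomial in the span of the $W_{\nu}$ with
$\nu\leq\la+b\beta$, where $\beta=(1,0,\dots,0,-1)$.
At $t=u=0$ the operator $D_r$ acts on $W_{\la}$ by
$q^{\la_{N-r+1}+\dots+\la_N}$, so that $D=\sum_r2^rD_r$ has distinct eigenvalues.
Solving the eigenvalue equation of $D$ order by order gives a unique solution
\begin{equation}\label{P}
P_{\la}=W_{\la}+\sum_{(a,b)\neq(0,0)}t^au^bP_{\la,a,b},\qquad
P_{\la,a,b}\in\operatorname{span}\{W_{\nu}:\nu\leq\la+b\beta,\ \nu\neq\la\}.
\end{equation}
(The normalization of $P_{\la}$ cancels from \eqref{index}.)
The $P_{\la}$ form a topological basis, and differences of their
$D$-eigenvalues are invertible. Therefore any operator commuting with $D$ is
diagonal in this basis. This applies to each $D_r$, and it follows that
$P_{\la+(1^N)}=\det\cdot\, P_{\la}$.
The coefficient of each power of $p$ in $P_{\la}$ is the unique solution of
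a finite linear system over $\Q(q,t)$. It is thus a Laurent polynomial in $x$
with coefficients rational in $t$.

Put $\omega=\Delta_NK$. From $\Gamma(qz)=\theta(z)\Gamma(z)$ one finds
\begin{equation}\label{adj}
\omega(y)A_I(y)=T_I\bigl(\omega(y)A_I(1/y)\bigr).
\end{equation}
Both sides have holomorphic coefficients, because the zeros of $\Delta_N$
cancel the poles of $A_I$. So $D_r$ is symmetric for the pairing
$\int_c\omega(y)f(y)g(1/y)$ of functions of equal degree, and the $P_{\la}$
with $\la_N=0$ are orthogonal. By \eqref{orth}, $\Nm_{\la}$ is a power series
in $t$ and $u$ with constant term $b_{\la}\neq 0$.

I also need the kernel identity of \cite{KN03,R06}. It says that, for $D_r$ taken
with any parameter $t'$ in place of $t$, the function
$\prod_{i,j=1}^N\Gamma(\tau x_i/y_j)/\Gamma(t'\tau x_i/y_j)$ has the same image
under $D_r$ acting on $x$ as under $D_r$ acting on $1/y$.
For $t'=pq/t$ this function is $\Phi(x,y)$, and conjugation by $K$ turns $t'$ into $t$.
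Hence $\Phi(x,y)/K(x)K(y)$ has the same property for the parameter $t$.
Together with \eqref{adj} this shows that
\begin{equation*}
f\mapsto\frac{1}{K(x)}\int_{w\det x}\Delta_N(y)\Phi(x,y)f(y)
\end{equation*}
commutes with every $D_r$. It preserves power series in $\tau$ and $u$.
Consequently there are series $\varphi_{\la}(w)$ such that
\begin{equation}\label{Q}
\int_{w\det x}\Delta_N(y)\Phi(x,y)P_{\la}(y)=\varphi_{\la}(w)K(x)P_{\la}(x).
\end{equation}
This is the diagonalization of the $Q$-operator; compare \cite{RR25}.
By orthogonality it is equivalent to
\begin{equation}\label{kernel}
\Phi(x,1/y)=K(x)K(y)\sum_{\la_N=0}
\frac{\varphi_{\la}(w)P_{\la}(x)P_{\la}(y)}{\Nm_{\la}},
\qquad w\det x\det y=1.
\end{equation}

\begin{proof}[Proof of \eqref{prod}]
Work modulo a fixed power of $p$ and take $\tau>0$ small, so that all coefficients
are analytic functions. For a symmetric $f$ with Laurent polynomial
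coefficients, and for $\abs{a_i}<\abs{c}^{1/n}<1/\abs{b_i}$, define
\begin{equation*}
J_n(a,b;c;f)=\prod_{i,j=1}^n\frac{1}{\Gamma(a_ib_j)}
\int_c\Delta_n(y)f(y)\prod_{i,j=1}^n\Gamma(a_i/y_j)\Gamma(b_iy_j).
\end{equation*}
This is symmetric in the $a_i$ and, separately, in the $b_i$.

The integral and the product dividing it are both singular at $a_nb_n=1$.
Let $n\geq 2$, $\abs{c}=\abs{\eta}=1$ and $c\neq\eta^n$.
Put $a_n=r\eta$ and $b_n=r/\eta$, and let $r\uparrow 1$.
Suppose that the remaining parameters tend to limits $a',b'$ in the punctured open
unit disc, and that $f$ varies continuously. Then
\begin{equation}\label{lim}
J_n(a,b;c;f)\to J_{n-1}\bigl(a',b';c/\eta;f(\,\cdot\,,\eta)\bigr).
\end{equation}
To see this, restrict the integral to the region where $y_n$ is the variable
nearest to $\eta$, and multiply by $n$. The normalized integrand is a
jointly continuous function times
\begin{equation*}
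\frac{1-r^2}{\abs{y_n-r\eta}^2}
\prod_{j<n}\frac{\abs{y_j-y_n}^2}{\abs{y_j-r\eta}^2}.
\end{equation*}
The first factor is the Poisson kernel, which concentrates at $y_n=\eta$.
Each other factor is at most $4/r$ on the region, and tends to $1$ unless $y_j=\eta$.
The exceptions form a null set in the fibre $y_n=\eta$. So only this fibre survives.
On it, the factors $\Gamma((y_j/\eta)^{\pm})$ cancel against $\Delta_n$, and
$\Gamma(a_i/\eta)\Gamma(b_i\eta)$ cancels against $\Gamma(a_ib_n)\Gamma(a_nb_i)$.
Since $(1-z)\Gamma(z)\to 1/(p;p)_{\infty}(q;q)_{\infty}$ as $z\to 1$, the constant
in $\Delta_n$ turns into that of $\Delta_{n-1}$. This gives \eqref{lim}.

I now claim that for $1\leq h\leq N$ and $k=N-h$,
\begin{multline}\label{step}
\varphi_{\la}(w)P_{\la}(\alpha t^{\rho_h},x)\\
=\Gamma(t)\,J_{k+1}\bigl((\tau^h\alpha,\tau x),(\tau^h/\alpha,\tau/x);
w\alpha\det x;P_{\la}(\alpha t^{\rho_{h-1}},\,\cdot\,)\bigr)
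\end{multline}
throughout the domain on which the right side is defined.
That domain is logarithmically convex, and on it $\tau^N<\abs{w}<\tau^{-N}$.
Equation \eqref{Q} at $x=(1,\dots,1)$ shows that $\varphi_{\la}$ is
holomorphic in this annulus. For $h=1$ the claim is \eqref{Q}, continued
analytically from the unit torus.

Assume \eqref{step} for some $h<N$. Take
\begin{equation*}
\tau x_k=r\eta,\qquad \tau^h/\alpha=r/\eta,\qquad
\abs{x_1}=\dots=\abs{x_{k-1}}=\abs{w\alpha\det x}=1,
\end{equation*}
and let $r\uparrow 1$. Then $\abs{w}=\tau^{1-h}$ lies in the annulus.
With $\alpha'=\tau^{h-1}\eta$ and $x'=(x_1,\dots,x_{k-1})$, the limit has
\begin{gather*}
(\alpha t^{\rho_h},x_k)=\alpha't^{\rho_{h+1}},\qquad
(\alpha t^{\rho_{h-1}},\eta)=\alpha't^{\rho_h},\\
\tau^h\alpha=\tau^{h+1}\alpha',\qquad \tau/x_k=\tau^{h+1}/\alpha',\qquad
w\alpha\det x/\eta=w\alpha'\det x'.
\end{gather*}
Thus \eqref{lim} yields \eqref{step} for $h+1$, with $\alpha',x',w$ of fixed moduli
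and generic arguments. Analytic continuation gives it on the whole domain.

Finally put $\alpha=1$ and $\abs{w}=\abs{x_i}=1$, and expand in $\tau$.
On clearing the gamma functions, \eqref{step} says that the right side of
\eqref{prod} equals $\varphi_{\la}(w)\psi_{\la,k}(x)$. The case $k=0$ reads
\begin{equation}\label{phi}
\varphi_{\la}(w)=\psi_{\la,1}(w)/\psi_{\la,0},
\end{equation}
and \eqref{prod} follows.
\end{proof}

\begin{proof}[Proof that \eqref{conv} implies convergence]
Let $\gamma_1\geq\dots\geq\gamma_N$ be the exponents of $\tau$ in
$(t^{\rho_{\nu_1}},\dots,t^{\rho_{\nu_l}})$. They are symmetric about $0$, and
$\gamma_1\leq N-1$. By \eqref{P}, $\psi_{\la}^{\nu}$ is $\tau^{-\la\cdot\gamma}$ times
a power series in $\tau$ and $v$. For $\nu=(N)$ and $\xi=1$ this power series
has constant term $1$. Moreover, $\gamma_1+\dots+\gamma_j$ is the maximum of
$\sum_im_i(\nu_i-m_i)$ over $0\leq m_i\leq\nu_i$ with $\sum_im_i=j$.
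So the term $\la$ of \eqref{index} is a power series times $\tau$ to the power
\begin{equation}\label{order}
\sum_{j=1}^{N-1}(\la_j-\la_{j+1})\min_{m\leq\mu,\ \abs{m}=j}\bigl(-(m,\mu-m)\bigr).
\end{equation}
By \eqref{conv} this is at least $\la_1$.
\end{proof}

For $\mathbf{k}=(k_1,\dots,k_s)$ with $0\leq k_a\leq N$, and sets $z_a$ of
$k_a$ variables, define
\begin{equation*}
F_{\mathbf{k}}^N=\sum_{\la_N=0}\delta^{\abs{\la}}\,
\frac{\psi_{\la,k_1}(z_1)\cdots\psi_{\la,k_s}(z_s)}
{\Nm_{\la}\,\psi_{\la,0}^{s-2}},\qquad \delta^N\prod_a\det z_a=1.
\end{equation*}
Entries $k_a=0$ may be dropped. For $N=1$ there is only one term.
For $N\geq 2$ the sum converges provided that
\begin{equation}\label{hook}
\sum_a\min(k_a,N-1)\geq 2N-1.
\end{equation}
Indeed, let $\abs{m}=j$. A row $(h,1^k)$ contributes to $(m,\mu-m)$ a product $AB$ with
$A+B=h$, $A\leq j$ and $B\leq N-j$. Since $AB/(A+B-1)$ is nondecreasing in
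$A,B\geq 1$, this contribution is at most $\max(h-1,0)\,j(N-j)/(N-1)$.
Summing over the rows and using \eqref{hook} gives \eqref{conv}.

Three of these sums are known from \eqref{kernel} and \eqref{phi}.
Write $x=z_1$, $y=z_2$, $H(x)=\prod_i\Gamma(\tau x_i^{\pm})$ and
$\Pi=\Phi(\delta x,1/y)$. Then
\begin{equation}\label{base}
\begin{aligned}
F^N_{(N-1,N-1,1)}&=\Gamma(\tau\delta^{\pm})H(\delta x)H(\delta y)\,\Pi,\\
F^N_{(N,N-1,1)}&=H(x)H(\delta x)\,\Pi,\\
F^N_{(N,N,1)}&=H(x)H(y)\,\Pi.
\end{aligned}
\end{equation}

Let $\mathbf{e}_a$ be the $a$th unit vector, and let $f$ be a symmetric series
in the variables of $F^N_{\mathbf{k}+\mathbf{e}_a}$. Call its $a$th set of
variables $y$, and put
\begin{equation*}
B_af=\int_c\frac{\Delta_{k_a+1}(y)}{K(y)}\,\Phi(z_a,y)f,\qquad
c=\delta^{-N}\prod_{b\neq a}(\det z_b)^{-1}.
\end{equation*}
This is a series in $\delta,z_1,\dots,z_s$, which are now unconstrained.
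Whenever both sums converge,
\begin{equation}\label{exch}
B_aF^N_{\mathbf{k}+\mathbf{e}_a}=B_bF^N_{\mathbf{k}+\mathbf{e}_b}.
\end{equation}
For by \eqref{prod} and \eqref{phi}, both sides equal the sum defining
$F^N_{\mathbf{k}}$ with an extra factor $\varphi_{\la}(w)$, where
$w\delta^N\prod_d\det z_d=1$.

The operator $B_a$ is injective. To see this, order terms first by the power of $v$
and then by the power of $\tau$. Using $\det y=c$, write the leading term of $f$ as
$v^i\tau^j\sum_{\nu}c_{\nu}W_{\nu}(y)$, with the last part of each $\nu$ zero.
At $v=0$ every power of a variable in $z_a$, positive or negative, enters
$\Phi(z_a,y)$ with the corresponding positive power of $\tau$.
So \eqref{orth} and \eqref{Cauchy} show that the part of $B_af$ of degree
$d\geq 0$ in $z_a$ is
\begin{equation}\label{lead}
v^i\tau^{j+d}\sum_{\abs{\nu}=d}c_{\nu}W_{\nu}(z_a)+\text{later terms}.
\end{equation}
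This determines all the $c_{\nu}$.

As an example take $N=3$ and $\mathbf{k}=(2,2,1)$. Then \eqref{exch} reads
$B_3F^3_{(2,2,2)}=B_1F^3_{(3,2,1)}$. By \eqref{base} the right side is the index of the
$SU(3)$ theory with six flavours, so this is the Argyres--Seiberg
equation by which the $E_6$ index was introduced in \cite{GRRY10}.
Injectivity shows that $\I_{(1^3),(1^3),(1^3)}$ is the only series that solves it.

\begin{proof}[Proof of \eqref{R0} and \eqref{R1}]
Let $R$ be the substitution $\delta\to 1/\delta$, $z_a\to\delta z_a$.
I first show that, if all $k_a\leq N-1$,
\begin{equation}\label{RF}
F^N_{\mathbf{k}}=
\begin{cases}
RF^N_{\mathbf{k}}&\text{if }\sum_ak_a=2N,\\
\Gamma(\tau\delta^{\pm})\,RF^{N-1}_{\mathbf{k}}&\text{if }\sum_ak_a=2N-1.
\end{cases}
\end{equation}
In each case $R$ carries the constraint on the right to the constraint on the left.
The kernel of $B_a$ does not depend on $N$, and is unchanged when $z_a$ and $y$ are both
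multiplied by $\delta$. Hence $B_a$ commutes with $R$, and it clearly commutes with
$\Gamma(\tau\delta^{\pm})$. By \eqref{exch} and injectivity, the identity in \eqref{RF} holds for
$\mathbf{k}+\mathbf{e}_a$ if and only if it holds for $\mathbf{k}+\mathbf{e}_b$.

Renumber so that $k_3\geq 1$. Move units one at a time from $k_3,\dots,k_s$
to $k_1$ and $k_2$, until $\mathbf{k}=(N,N-1,1)$ in the first case and
$\mathbf{k}=(N-1,N-1,1)$ in the second. All sums met on the way converge
by \eqref{hook}. (For $F^{N-1}$ with $N\geq 3$, note that at most two entries equal $N-1$.)
At the end points \eqref{RF} follows from \eqref{base}, because
$R\Pi=\Pi$ and $R$ interchanges $H(x)$ and $H(\delta x)$.
This proves \eqref{RF}.

Next, let $\varepsilon=1$, so that $(e,\mu-e)=-1$. If $\mu-e=m+m'$ with
$\abs{m},\abs{m'}>0$, then one of the integers $(e,m)$ and $(e,m')$ is nonnegative,
say the second. Then $(m,m')\leq(m+e,m')<0$. So $\mu-e$ is convergent.

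Now put $k_a=N-\mu_{a,1}$, so that $\sum_ak_a=2N-\varepsilon$. Divide \eqref{RF} by
the $R$-invariant product $\prod_aK(z_a)$, and substitute
\begin{equation}\label{subs}
z_a=(\zeta_{a,2}t^{\rho_{\mu_{a,2}}},\zeta_{a,3}t^{\rho_{\mu_{a,3}}},\dots).
\end{equation}
The gamma functions in $\psi_{\la,k}/K$ that depend on the variables become
products of factors
\begin{equation}\label{cross}
\prod_{z\in\zeta t^{\rho_l}}\Gamma(\tau^{h+1}z^{\pm})
=\prod_{j=1}^l\Gamma(\tau^{h-l+2j}\zeta^{\pm}).
\end{equation}
Here $l\leq h$ for $F^N$ and $l\leq h+1$ for $F^{N-1}$, so all these powers of $\tau$
are positive. Combine this with \eqref{P} and \eqref{order}. It follows that the coefficient of
each power of $p$ is a sum of monomials whose orders in $\tau$ tend to infinity,
both before and after the substitution. The substitution may therefore be made
termwise, and it commutes with $R$.

If $l\leq h$ then \eqref{cross} is exactly the factor of $\psi_{\la}^{\nu}$ that
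couples the first part $h$ to the part $l$. If $l=h+1$ it is that factor times
$\Gamma(\tau\zeta^{\pm})$. The only factors of \eqref{index} still missing are
$\Gamma(t)^{-s}$ and those that couple two parts with $i,j\geq 2$.
Their product $U$ is $R$-invariant and is the same for $\mu$ and $\mu-e$.
Multiplying by $U$ turns the two cases of \eqref{RF} into \eqref{R0} and \eqref{R1}.
\end{proof}

\begin{proof}[Proof of \eqref{int}]
For $N=1$ the sum is $1$, so let $N\geq 2$.
Call a series \emph{integral} if its coefficients, expanded about $q=0$, lie
in $\Z[[q]]$. By \eqref{orth}, $B_a$ preserves integrality.
Conversely, let $B_af$ be integral, and suppose that $f$ is not.
Subtract from $f$ all terms that precede the first nonintegral one.
Then \eqref{lead} shows that the $c_{\nu}$ of that term are integral,
a contradiction.

Integral series lie in the ring of power series in $p$ and $q$ whose coefficients are
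Laurent series in $\tau$. On this ring $B_a$ commutes with the interchange of
$p$ and $q$. It is also injective there: take a term of lowest total degree in $p$ and $q$,
and use \eqref{lead} with $q=0$. Hence, by \eqref{exch}, property \eqref{int} holds for
$F^N_{\mathbf{k}+\mathbf{e}_a}$ if and only if it holds for
$F^N_{\mathbf{k}+\mathbf{e}_b}$.

Let all $k_a\leq N-1$, and use induction on $\sum_ak_a\geq 2N-1$.
If the sum is $2N-1$, move units to reach the first product in \eqref{base}.
If it is larger, move units to $k_1$ until $k_1=N$. This preserves \eqref{hook}. Since
\begin{equation*}
\psi_{\la,N}(y)=H(y)\,y_N^{\abs{\la}}\,\psi_{\la,N-1}(y_1/y_N,\dots,y_{N-1}/y_N),
\end{equation*}
the resulting sum is $H(y)$ times the sum with $k_1=N-1$, up to a monomial
change of variables. The induction hypothesis applies to the latter.

For a general convergent $\mu$ take $k_a=N-\mu_{a,1}$, whose sum is
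$2N-\varepsilon\geq 2N-1$. As above, $\I_{\mu}$ arises from $F^N_{\mathbf{k}}$ by
division by $\prod_aK(z_a)$, the substitution \eqref{subs} and multiplication by $U$.
Each step preserves \eqref{int}.
\end{proof}

\begin{proof}[Proof of \eqref{Weyl}]
In every case of \eqref{list} one has $\sum_a1/l_a=s-2$, so that $\varepsilon=0$.
Let $\abs{m}=j$ with $0<j<N$. A row with $l$ parts $N/l$ contributes at most
$j(N-j)/l$ to $(m,\mu-m)$, with equality only if all entries of that row of $m$
equal $j/l$. Before the last part is split this gives $(m,\mu-m)\leq 0$.
If $n=1$ the inequality is strict, since $0<j/l_s<1$.
If $n>1$, let $d$ be the sum of the two entries of $m$ that belong to the parts
$n-1$ and $1$. Splitting lowers their contribution $d(n-d)$ by $d$ or by $n-d$.
In the case of equality $d=j/l_s$ lies strictly between $0$ and $n$, so the
inequality again becomes strict. Thus $\mu$ is convergent.

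Join the node $\delta$ to each $\xi_{a,2}/\xi_{a,1}$, and join consecutive
ratios in each row. The variables listed after \eqref{Weyl} then form the Dynkin diagram of
$\mathfrak{g}$. The simple reflection at $\xi_{a,i+1}/\xi_{a,i}$ interchanges two
variables belonging to equal parts, and so fixes $\I_{\mu}$.
The simple reflection at $\delta$ inverts $\delta$, multiplies each
$\xi_{a,2}/\xi_{a,1}$ by $\delta$ and fixes the other consecutive ratios.
It fixes $\I_{\mu}$ by \eqref{R0}.
\end{proof}

\begin{proof}[Proof of \eqref{sum}]
For $N=1$ both sides are $1$. For $N\geq 2$ one has
$2=(\mu,\mu)\leq N\varepsilon$, so that $\varepsilon=1$ and $\mu-e$ is again rigid.
By \eqref{R1} and induction, $\I_{\mu}$ is a finite product of factors
$\Gamma(\tau M)$ with $M$ a monomial. The coefficient of $\tau p^0$ in this product is
$\sum M/(1-q)$.

By \eqref{order}, only $\la=(1^j)$ with $0<j<N$ contributes to the same coefficient of
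\eqref{index}. For such $\la$ and $p=0$, the polynomial $P_{\la}$ is the $j$th
elementary symmetric function, and $\Nm_{\la}=1-q+O(t)$.
Its contribution is therefore $\sum\xi^m/(1-q)$, summed over the arrays $m\leq\mu$ with
$\abs{m}=j$ and $(m,\mu-m)=-1$. This identifies the monomials $M$.
\end{proof}

\bibliographystyle{amsplain}

\begin{thebibliography}{99}

\bibitem{AMS18}
P. Agarwal, K. Maruyoshi and J. Song,
\textit{A ``Lagrangian'' for the $E_7$ superconformal theory},
JHEP \textbf{05} (2018), 193.

\bibitem{A18}
T. Arakawa,
\textit{Chiral algebras of class $\mathcal{S}$ and Moore--Tachikawa varieties},
arXiv:1811.01577.

\bibitem{AS07}
P. C. Argyres and N. Seiberg,
\textit{S-duality in $N=2$ supersymmetric gauge theories},
JHEP \textbf{12} (2007), 088.

\bibitem{BBT09}
F. Benini, S. Benvenuti and Y. Tachikawa,
\textit{Webs of five-branes and $N=2$ superconformal field theories},
JHEP \textbf{09} (2009), 052.

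\bibitem{BTX10}
F. Benini, Y. Tachikawa and D. Xie,
\textit{Mirrors of 3d Sicilian theories},
JHEP \textbf{09} (2010), 063.

\bibitem{BFN19}
A. Braverman, M. Finkelberg and H. Nakajima,
\textit{Ring objects in the equivariant derived Satake category from Coulomb branches},
Adv. Theor. Math. Phys. \textbf{23} (2019), 253--344.

\bibitem{vdB11}
F. J. van de Bult,
\textit{An elliptic hypergeometric integral with $W(F_4)$ symmetry},
Ramanujan J. \textbf{25} (2011), 1--20.

\bibitem{CD10}
O. Chacaltana and J. Distler,
\textit{Tinkertoys for Gaiotto duality},
JHEP \textbf{11} (2010), 099.

\bibitem{CB03}
W. Crawley-Boevey,
\textit{On matrices in prescribed conjugacy classes with no common invariant
subspace and sum zero},
Duke Math. J. \textbf{118} (2003), 339--352.

\bibitem{GPRR10}
A. Gadde, E. Pomoni, L. Rastelli and S. S. Razamat,
\textit{S-duality and 2d topological QFT},
JHEP \textbf{03} (2010), 032.

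\bibitem{GRRY10}
A. Gadde, L. Rastelli, S. S. Razamat and W. Yan,
\textit{The superconformal index of the $E_6$ SCFT},
JHEP \textbf{08} (2010), 107.

\bibitem{GRRY13}
A. Gadde, L. Rastelli, S. S. Razamat and W. Yan,
\textit{Gauge theories and Macdonald polynomials},
Comm. Math. Phys. \textbf{319} (2013), 147--193.

\bibitem{G12}
D. Gaiotto,
\textit{$N=2$ dualities},
JHEP \textbf{08} (2012), 034.

\bibitem{GRR13}
D. Gaiotto, L. Rastelli and S. S. Razamat,
\textit{Bootstrapping the superconformal index with surface defects},
JHEP \textbf{01} (2013), 022.

\bibitem{GR12}
D. Gaiotto and S. S. Razamat,
\textit{Exceptional indices},
JHEP \textbf{05} (2012), 145.

\bibitem{KN03}
Y. Kajihara and M. Noumi,
\textit{Multiple elliptic hypergeometric series. An approach from the
Cauchy determinant},
Indag. Math. (N.S.) \textbf{14} (2003), 395--421.

\bibitem{K96}
N. M. Katz,
\textit{Rigid Local Systems},
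(Princeton University Press, Princeton, 1996).

\bibitem{KMS03}
V. B. Kuznetsov, V. V. Mangazeev and E. K. Sklyanin,
\textit{$Q$-operator and factorised separation chain for Jack polynomials},
Indag. Math. (N.S.) \textbf{14} (2003), 451--482.

\bibitem{LNS22}
E. Langmann, M. Noumi and J. Shiraishi,
\textit{Construction of eigenfunctions for the elliptic Ruijsenaars
difference operator},
Comm. Math. Phys. \textbf{391} (2022), 901--950.

\bibitem{M95}
I. G. Macdonald,
\textit{Symmetric Functions and Hall Polynomials}, second edition,
(Oxford University Press, Oxford, 1995).

\bibitem{MN97}
J. A. Minahan and D. Nemeschansky,
\textit{Superconformal fixed points with $E_n$ global symmetry},
Nuclear Phys. B \textbf{489} (1997), 24--46.

\bibitem{Rains10}
E. M. Rains,
\textit{Transformations of elliptic hypergeometric integrals},
Ann. of Math. (2) \textbf{171} (2010), 169--243.

\bibitem{RR25}
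E. M. Rains and H. Rosengren,
\textit{$Q$-operators for the Ruijsenaars model},
arXiv:2503.18057.

\bibitem{R87}
S. N. M. Ruijsenaars,
\textit{Complete integrability of relativistic Calogero--Moser systems and
elliptic function identities},
Comm. Math. Phys. \textbf{110} (1987), 191--213.

\bibitem{R06}
S. N. M. Ruijsenaars,
\textit{Zero-eigenvalue eigenfunctions for differences of elliptic
relativistic Calogero--Moser Hamiltonians},
Theoret. and Math. Phys. \textbf{146} (2006), 25--33.

\bibitem{SW06}
V. P. Spiridonov and S. O. Warnaar,
\textit{Inversions of integral operators and elliptic beta integrals on
root systems},
Adv. Math. \textbf{207} (2006), 91--132.

\bibitem{W05}
S. O. Warnaar,
\textit{Summation formulae for elliptic hypergeometric series},
Proc. Amer. Math. Soc. \textbf{133} (2005), 519--527.

\end{thebibliography}

\end{document}
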